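\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\dbar}{\overline\partial}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Tc}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde\Omega}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Fefferman's Theorem on Nonsmooth Domains]{Fefferman's Mapping Theorem on Nonsmooth Strongly Pseudoconvex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32H40 (primary), 32A25, 32H35 and 32T15 (secondary)}
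\keywords{Proper holomorphic maps, Bergman kernel, Szeg\H o kernel, minimal smoothness}

\begin{document}

\begin{abstract}
We prove that a proper holomorphic map between bounded $C^{1,1}$ strongly pseudoconvex domains in $\C^n$, $n\ge2$, is of class $C^{3/2}$ up to the boundary, with nowhere vanishing Jacobian. The exponent is sharp, already for $C^2$ boundaries. On the same domains we prove Calder\'on--Zygmund estimates for the Bergman and Szeg\H o kernels, so both projections are bounded on $L^p$ for $1<p<\infty$. The proof adapts Yao's reverse integration by parts along constant transversal directions.
\end{abstract}
\maketitle

\section{Introduction}

This paper determines the boundary regularity of proper holomorphic maps between strongly pseudoconvex domains whose boundaries have only two bounded derivatives.

\begin{thm}\label{Thm::Map}
Let $n\ge2$, let $\Omega,\tO\subset\C^n$ be bounded $C^{1,1}$ strongly pseudoconvex domains, and let $F:\Omega\to\tO$ be a proper holomorphic map. Then:
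\begin{enumerate}[(i)]
\item {\normalfont(Regularity)} $F$ extends to a map of class $C^{3/2}(\overline\Omega)$.
\item {\normalfont(Nondegeneracy)} $\det F'$ has no zero on $\overline\Omega$.
\end{enumerate}
In particular a biholomorphism $\Omega\to\tO$ extends to a $C^{3/2}$ diffeomorphism of the closures.
\end{thm}

We call $\Omega$ \emph{$C^{1,1}$ strongly pseudoconvex} if $\Omega=\{\rho<0\}$, where $\rho$ is $C^{1,1}$ on a neighborhood of $\overline\Omega$, $\nabla\rho\ne0$ on $b\Omega$, and $\rho-c_0|z|^2$ is plurisubharmonic for some $c_0>0$. All $C^2$ strongly pseudoconvex domains are of this type. So are all $C^{1,1}$ strongly $\C$-linearly convex domains, by Lemma~\ref{Lem::CConvex}. The class $C^{3/2}$ consists of the functions whose first derivatives are H\"older continuous of order $\frac12$.

The example in Appendix~\ref{Sec::Example} shows that no exponent above $\frac32$ is possible, even for $C^2$ boundaries. For such boundaries it was, to our knowledge, unknown whether $F$ is Lipschitz.

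The main step is a kernel estimate. Put $\delta=-\rho$ and
\[
d(z,w)=\delta(z)+\delta(w)+|\partial\rho(z)\cdot(w-z)|+|w-z|^2,\qquad z,w\in\overline\Omega.
\]

\begin{thm}\label{Thm::Kernel}
Let $\Omega\subset\C^n$, $n\ge2$, be a bounded $C^{1,1}$ strongly pseudoconvex domain. Let $K$ be its Bergman kernel and $Q=n+1$, or let $K$ be its Szeg\H o kernel for surface measure and $Q=n$. There are $C,c>0$ such that for $z,z',w\in\Omega$,
\begin{align}
|K(z,w)|&\le C\,d(z,w)^{-Q},\label{Eqn::Size}\\
|\nabla_zK(z,w)|&\le C\,d(z,w)^{-Q-1}\log\frac{2d(z,w)}{\delta(z)},\label{Eqn::Grad}\\
|K(z,w)-K(z',w)|&\le C\,d(z,z')^{\frac12}d(z,w)^{-Q-\frac12}\qquad\text{if }d(z,z')\le c\,d(z,w).\label{Eqn::CZ}
\end{align}
\end{thm}

\begin{cor}\label{Cor::Lp}
On such a domain the Bergman projection is bounded on $L^p(\Omega)$ for $1<p<\infty$. The Szeg\H o projection is a Calder\'on--Zygmund operator on $(b\Omega,d)$. It is of weak type $(1,1)$ and bounded on $L^p(b\Omega)$ for $1<p<\infty$.
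\end{cor}

\subsection{Earlier obstructions and the directional argument}
Two standard approaches to the mapping problem need more than two derivatives of $\rho$. The first compares the Bergman projection with a Cauchy--Fantappi\`e operator. The kernel of that operator contains $\nabla^2\rho$, and one uses regularity of $\nabla^2\rho$ to show that its skew-adjoint part is smoothing. The second lifts $F$ to the manifold of complex tangent spaces and reflects across it. For a $C^{1,1}$ boundary this manifold is only Lipschitz.

Yao \cite{Yao} met a related obstruction when solving $\dbar$ for distributions on $C^{1,1}$ domains. He writes the datum as a sum of pure derivatives $D_v^mg_v$ along constant transversal directions $v$, where each $g_v$ is given by a one-sided convolution that commutes with $\dbar$. Each direction has its own defining function $r_v$ with $D_vr_v\equiv1$. One can then integrate by parts $m$ times, for any $m$, without using a third derivative of the boundary.

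We apply this device to the inner product itself. For holomorphic $h,g$ and a cutoff function $\chi$, we obtain
\begin{equation}\label{Eqn::Idea}
\int_\Omega\chi h\bar g=\int_\Omega a\,r_v^{2m}\,D_v^mh\,\overline{D_v^mg}+\{\text{terms with a spare factor }r_v\},
\end{equation}
with $a$ Lipschitz. Unlike in \cite{Yao}, we have to separate $h$ from $\bar g$, so we use the two complex halves of $D_v$. Each step then differentiates the rough coefficient once. That term is set aside and never differentiated again.

The large power of $r_v$ in \eqref{Eqn::Idea} makes up for the missing smoothness. By H\"ormander's estimate, the Bergman kernel with weight $\delta^{2m}$ decays to a high order off the diagonal. We write this weighted kernel as $D_v^mg$, up to a small error, with $g$ a one-sided convolution along $v$. Then \eqref{Eqn::Idea} becomes a pointwise bound for $D_v^mh$. As we only need pointwise bounds, polarization in $v$ replaces the Littlewood--Paley construction of \cite{Yao}.

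Theorem~\ref{Thm::Kernel} implies that $F$ is H\"older continuous of every order less than $1$. To reach $\frac32$ we again treat one direction at a time. On the discs parallel to $v$ we use $r_v$ to build an approximate reflection, and this bounds the normal component of $D_v^3F$. The Levi form then controls the other components, with a loss of half a derivative.

\subsection{Historical remarks}
For $C^2$ strongly pseudoconvex domains, extension of class $C^{1/2}$ goes back to Henkin \cite{Hen} and Pinchuk \cite{Pin74}. Pinchuk \cite{Pin78} also showed that proper maps between such domains are unbranched in the interior. Fefferman \cite{Fef} proved smooth extension of biholomorphisms when the boundaries are smooth. Other proofs are due to Bell--Ligocka \cite{BL} and Nirenberg--Webster--Yang \cite{NWY}.

Finite smoothness was studied by Ligocka \cite{Lig}, Lempert \cite{Lem}, Pinchuk--Khasanov \cite{PK} and Khurumov \cite{Khu}. For boundaries of class $C^k$ with real $k>2$, the sharp loss is half a derivative \cite{Khu}. The case $k=2$ remained open. It is discussed by Sukhov \cite{Suk}, whose results give H\"older exponents below $1$.

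On smooth domains the kernel estimates follow from the expansions in \cite{Fef,BS}. Lanzani and Stein proved $L^p$ boundedness of the Bergman \cite{LS12} and Szeg\H o \cite{LS17} projections on $C^2$ strongly pseudoconvex domains. Their method uses the continuity of $\nabla^2\rho$ and gives no pointwise bounds. Weighted and endpoint estimates under more smoothness are in \cite{WW,SW}. On $C^{1,1}$ strongly $\C$-linearly convex domains, $L^p$ bounds were known for non-orthogonal projections, namely the Cauchy--Leray integral \cite{LS14} and the skew Bergman projection of \cite{Yao}. As far as we know, Corollary~\ref{Cor::Lp} is new for $C^{1,1}$ boundaries, and Theorem~\ref{Thm::Kernel} and the weak type bound are new for $C^2$ boundaries.

Several ingredients besides \cite{Yao} are borrowed. Section~\ref{Sec::Weighted} follows the twisting argument of Berndtsson--Charpentier \cite{BC}; see also Delin \cite{Del}. A single step of our integration by parts is the one behind Bell's operators, and the passage from the kernel to the map follows \cite{BL,Bell}. The use of transversal discs and of the Levi form in Section~\ref{Sec::Discs} is modeled on the reflection method of \cite{NWY,PK}.

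\subsection{Organization and notation}
Section~\ref{Sec::Weighted} estimates the weighted Bergman kernel. Section~\ref{Sec::Direction} contains the directional argument, and Section~\ref{Sec::Kernel} deduces Theorem~\ref{Thm::Kernel} and Corollary~\ref{Cor::Lp}. Section~\ref{Sec::Discs} gives two estimates for third derivatives of maps, and Section~\ref{Sec::Proof} proves Theorem~\ref{Thm::Map}. Appendix~\ref{Sec::Review} collects the elementary geometry and the quoted results, which are used throughout.

We write $x\lesssim y$ for $x\le Cy$, and $x\approx y$ for $x\lesssim y\lesssim x$. Constants may depend on the domains, on $F$ and on fixed exponents. They never depend on points or directions. For $v\in\C^n$ the real directional derivative is $D_v=\partial_v+\dbar_v$, where $\partial_v=\sum v_j\partial/\partial z_j$. Thus $D_vh=\partial_vh$ for holomorphic $h$. The Levi form of $\phi$ is $\Lc\phi(X)=\sum\phi_{j\bar k}X_j\bar X_k$, and
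\[
\Theta_w(X)=\frac{|X|^2}{\delta(w)}+\frac{|\partial\rho(w)\cdot X|^2}{\delta(w)^2}.
\]

We treat the two kernels together, with $\kappa=1$ in the Bergman case and $\kappa=0$ in the Szeg\H o case. Then $Q=n+\kappa$. We denote the Bergman space, respectively the Hardy space, by $\Hc$, and the inner product of $L^2(\Omega)$, respectively $L^2(b\Omega)$, by $\langle\cdot,\cdot\rangle$. Put $d\mu=\delta^\kappa dV$ and
\[
\Tc\phi(z)=\delta(z)^2\int_\Omega\frac{\phi(w)\,d\mu(w)}{d(z,w)^{Q+3}},\qquad
\Ic\phi(z)=\int_\Omega\frac{\phi(w)\,d\mu(w)}{d(z,w)^{Q+3/4}}.
\]
Objects attached to $\tO$ carry a tilde.

\section{Weighted Estimates for Bergman Kernels}\label{Sec::Weighted}

Let $P_M$ be the reproducing kernel of the space $A^2(\delta^M)$ of holomorphic functions in $L^2(\Omega,\delta^MdV)$.

\begin{prop}\label{Prop::Weighted}
For every $N\ge1$ there is an $M_0$ such that for each $M\ge M_0$,
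\[
|P_M(w,z)|\lesssim\big(\delta(z)\delta(w)\big)^{-\frac{M+n+1}2}\Big(\frac{\delta(z)\delta(w)}{d(z,w)^2}\Big)^N,\qquad z,w\in\Omega.
\]
\end{prop}

\begin{proof}
Fix $z$ and put
\[
W(w)=\delta(z)^2+\delta(w)^2+|\partial\rho(z)\cdot(w-z)|^2+|w-z|^4\approx d(z,w)^2.
\]
If $\Theta_w(X)\le1$, then $|X|^2\le\delta(w)$ and $|\partial\rho(w)\cdot X|\le\delta(w)$. As $\partial\rho$ is Lipschitz, also $|\partial\rho(z)\cdot X|\lesssim d(z,w)$. Differentiating $W$ term by term gives $|\partial W\cdot X|+|\Lc W(X)|\lesssim W$ for such $X$, at almost every $w$.

For $\eta>0$ let
\[
\varphi=-M\log\delta,\qquad\psi=2N\log\frac{W}{\delta(z)(\delta+\eta)}.
\]
Both are locally $C^{1,1}$ in $\Omega$, and $\psi$ is bounded. The function $-\log(\delta+\eta)$ is plurisubharmonic. Hence, almost everywhere and with $c,C$ depending only on $\rho$,
\[
\Lc\varphi\ge cM\Theta,\qquad\Lc\psi\ge-CN\Theta,\qquad|\partial\psi\cdot X|^2\le CN^2\Theta(X).
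\]
For $M\ge M_0(N)$ we get $\Lc(\varphi+\psi)(X)\ge4|\partial\psi\cdot X|^2$. This also holds in the sense of currents.

Let $p=P_M(\cdot,z)$ and $I^2=\int|p|^2e^{\psi-\varphi}<\infty$. Apply \eqref{Eqn::Hormander} to $\dbar(e^\psi p)=e^\psi p\,\dbar\psi$ with the weight $\varphi+\psi$. We obtain $e^\psi p=f+u$, where $f$ is holomorphic and
\[
\int|u|^2e^{-\varphi-\psi}\le\tfrac14I^2,\qquad\int|f|^2e^{-\varphi-\psi}\le\tfrac94I^2.
\]
In particular $f\in A^2(\delta^M)$, so
\[
I^2=\int(f+u)\bar p\,e^{-\varphi}\le|f(z)|+\tfrac12I^2.
\]
On the set $E(z)$ of Lemma~\ref{Lem::Geom} we have $e^\psi\lesssim1$, so $|f(z)|\lesssim\delta(z)^{-(M+n+1)/2}I$ by \eqref{Eqn::Mean}. Thus $I^2\lesssim\delta(z)^{-M-n-1}$, uniformly in $\eta$. Letting $\eta\to0$ gives
\[
\int_\Omega|p|^2\Big(\frac{d(z,\cdot)^2}{\delta(z)\,\delta}\Big)^{2N}\delta^M\,dV\lesssim\delta(z)^{-M-n-1}.
\]
Now apply \eqref{Eqn::Mean} to $p$ on $E(w)$.
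\end{proof}

From now on $A=n+2$ and $N=A+Q/2$. We fix an integer $m\ge A$ such that $M:=2m-1+\kappa\ge M_0$. Then $(M+n+1)/2=m+Q/2$. By the proposition and Cauchy's estimates, $k_z:=\delta(z)^mP_M(\cdot,z)$ satisfies
\begin{equation}\label{Eqn::k}
|\nabla^jk_z(w)|\lesssim\delta(z)^A\,\delta(w)^{A-m-j}\,d(z,w)^{-2A-Q},\qquad0\le j\le m.
\end{equation}

\section{Reverse Integration by Parts along One Direction}\label{Sec::Direction}

Fix a small $R>0$ and then $0<\eps_0\ll R$. Let $z\in\Omega$ with $\delta(z)\le\eps_0$. We call a unit vector $v$ \emph{transversal at $z$} if its angle with $\nabla\delta(z)$ is at most $\pi/3$. Then $D_v\delta\approx1$ on a ball about $z$ whose radius is fixed and much larger than $R$. For $w\in B(z,4R)$, the line $w+\R v$ meets $b\Omega$ in this ball at exactly one point, which we write as $w-r_v(w)v$.

By the implicit function theorem $r=r_v$ is $C^{1,1}$, uniformly in $z$ and $v$, and $D_vr\equiv1$. The function $b=\partial_vr$ is Lipschitz and $\re b=\frac12$. The quotient
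\[
\delta(w)/r(w)=\int_0^1D_v\delta\big(w-s\,r(w)v\big)\,ds
\]
is Lipschitz and comparable to $1$. For $w\in\overline\Omega\cap B(z,3R)$, $x\in\overline\Omega$ and $0\le t\le R$ we have
\begin{equation}\label{Eqn::Ray}
\delta(w+tv)\approx\delta(w)+t,\qquad d(x,w+tv)\approx d(x,w)+t.
\end{equation}
The second relation follows from the first by Lemma~\ref{Lem::Geom}(i), because $d(w,w+tv)\lesssim\delta(w)+t$.

\begin{lem}\label{Lem::Parts}
Let $a$ be Lipschitz on $\overline\Omega$ and vanish outside $B(z,R)$. Let $h,g$ be holomorphic near $\overline\Omega\cap\overline{B(z,R)}$. For every integer $l\ge1$,
\begin{align}
\int_{b\Omega}ah\bar g\,dS&=-\int_\Omega\frac{a|\nabla r|}{\bar b}\,h\,\overline{D_vg}-\int_\Omega\dbar_v\Big(\frac{a|\nabla r|}{\bar b}\Big)h\bar g,\label{Eqn::P0}\\
l\int_\Omega a\,r^{l-1}h\bar g&=-\int_\Omega\frac a{\bar b}\,r^l\,h\,\overline{D_vg}-\int_\Omega\dbar_v\Big(\frac a{\bar b}\Big)r^lh\bar g,\label{Eqn::P1}\\
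l\int_\Omega a\,r^{l-1}h\bar g&=-\int_\Omega\frac ab\,r^l\,(D_vh)\,\bar g-\int_\Omega\partial_v\Big(\frac ab\Big)r^lh\bar g.\label{Eqn::P2}
\end{align}
\end{lem}

\begin{proof}
For a Lipschitz function $\Phi$ vanishing outside $B(z,R)$, the divergence theorem gives $\int_\Omega\dbar_v\Phi=-\int_{b\Omega}\Phi\,\bar b\,|\nabla r|^{-1}dS$. Take $\Phi=a|\nabla r|\bar b^{-1}h\bar g$ for \eqref{Eqn::P0} and $\Phi=a\bar b^{-1}r^lh\bar g$ for \eqref{Eqn::P1}. Formula \eqref{Eqn::P2} follows from \eqref{Eqn::P1} by conjugation.
\end{proof}

For $h\in\Hc$ we apply these formulas to $h^\eps=h(\cdot+\eps v)$. As $\eps\to0$, $h^\eps\to h$ in $L^2(\Omega\cap B(z,2R))$. Cauchy's estimates then give
\begin{equation}\label{Eqn::Limit}
r^jD_v^jh^\eps\to r^jD_v^jh\quad\text{in }L^2(\Omega\cap B(z,R)),\qquad j\ge0.
\end{equation}
If $\kappa=0$, then also $h^\eps\to h$ in $L^2(b\Omega\cap B(z,R))$, by dominated nontangential convergence.

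\begin{cor}\label{Cor::Bell}
If $h\in\Hc$ and $u$ is Lipschitz on $\overline\Omega$, then
\[
|\langle h,u\rangle|\lesssim(\|u\|_\infty+\|\nabla u\|_\infty)\int_\Omega|h|\,d\mu.
\]
\end{cor}

\begin{proof}
Use a partition of unity. The piece with compact support in $\Omega$ is trivial. For a boundary piece $\chi u$, apply \eqref{Eqn::P0}, or \eqref{Eqn::P1} with $l=1$, to $a=\chi\bar u$, $h^\eps$ and $g=1$. Then let $\eps\to0$.
\end{proof}

We next write $k_z$ as an $m$-th derivative along $v$. For $w\in\overline\Omega\cap B(z,2R)$ put
\begin{equation}\label{Eqn::g}
g(w)=\frac{(-1)^m}{(m-1)!}\int_0^Rt^{m-1}k_z(w+tv)\,dt.
\end{equation}
Let $\chi\in C_c^\infty(B(z,R))$ be a translate of a fixed real cutoff function, with $\chi=1$ on $B(z,R/2)$.

\begin{prop}\label{Prop::Test}
The function $g$ is continuous on $\overline\Omega\cap B(z,2R)$ and holomorphic in the interior, and
\begin{equation}\label{Eqn::gEst}
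|D_v^mg-k_z|\lesssim\delta(z)^A,\qquad\delta^l|D_v^lg|\lesssim\delta(z)^Ad(z,\cdot)^{-A-Q}\quad(0\le l\le m).
\end{equation}
Moreover there is a Lipschitz function $u$ on $\overline\Omega$ with $\|u\|_\infty+\|\nabla u\|_\infty\lesssim\delta(z)^A$ such that $G_{z,v}:=\chi g-u$ is holomorphic in $\Omega$. In particular $G_{z,v}\in\Hc$ and
\begin{equation}\label{Eqn::GEst}
|G_{z,v}(w)|\lesssim\delta(z)\,d(z,w)^{-Q-1},\qquad w\in\Omega.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{Eqn::k} and \eqref{Eqn::Ray}, the integrand in \eqref{Eqn::g} is $O(t^{A-1})$ for fixed $z$. So $g$ is continuous, and holomorphic in the interior. Taylor's formula gives
\[
D_v^mg(w)=k_z(w)-\sum_{j<m}\frac{(-R)^j}{j!}D_v^jk_z(w+Rv),
\]
and the sum is $O(\delta(z)^A)$ by \eqref{Eqn::k}. With $d=d(z,w)\ge\delta(w)$ we also have
\[
\delta(w)^l|D_v^lg(w)|\lesssim\delta(z)^A\int_0^R\frac{(\delta(w)+t)^{A-1}}{(d+t)^{2A+Q}}\,dt\lesssim\delta(z)^Ad^{-A-Q}.
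\]
This proves \eqref{Eqn::gEst}.

For $\nu\ge0$ let $t_\nu=2^{-\nu}R$, and let $g_\nu$ be the part of \eqref{Eqn::g} with $t_{\nu+1}\le t\le t_\nu$. For small $c>0$ the set $\Omega_\nu=\{\rho<ct_\nu\}$ is pseudoconvex, and $\delta(w+tv)\gtrsim t_\nu$ for these $t$ and all $w\in\Omega_\nu\cap B(z,2R)$. So $g_\nu$ is holomorphic on $\Omega_\nu\cap B(z,2R)$. If also $|w-z|\ge R/4$, then $d(z,w+tv)\gtrsim1$, and therefore
\begin{equation}\label{Eqn::gnu}
|g_\nu(w)|\lesssim\delta(z)^At_\nu^A.
\end{equation}
By \eqref{Eqn::Hormander} with the weight $|w|^2$, there is a solution of $\dbar u_\nu=g_\nu\dbar\chi$ with $\|u_\nu\|_{L^2(\Omega_\nu)}\lesssim\delta(z)^At_\nu^A$.

Every point of $\overline\Omega$ is the center of a ball in $\Omega_\nu$ of radius $c't_\nu\le R/8$. If this ball lies in $B(z,R/2)$, then $u_\nu$ is holomorphic on it. Otherwise it misses $B(z,R/4)$; then $\chi g_\nu-u_\nu$ is holomorphic on it and \eqref{Eqn::gnu} applies. In both cases Cauchy's estimates give
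\[
|u_\nu|+|\nabla u_\nu|\lesssim\delta(z)^At_\nu^{A-n-1}=\delta(z)^At_\nu\qquad\text{on }\overline\Omega.
\]
Hence $u=\sum u_\nu$ has the required properties. Finally \eqref{Eqn::GEst} follows because $\delta(z)\le d(z,w)\lesssim1$.
\end{proof}

For holomorphic $h$ write $H_j=\delta^j|\nabla^jh|$. Up to a constant, $H_j(w)$ is at most the mean of $|h|$ over $B(w,c\delta(w))$. On this ball $\delta$ and $d(z,\cdot)$ vary by bounded factors. Fubini's theorem gives
\begin{equation}\label{Eqn::THj}
\Tc H_j\lesssim\Tc|h|.
\end{equation}

\begin{prop}\label{Prop::Pointwise}
If $\delta(z)\le\eps_0$ and $v$ is transversal at $z$, then for all $h\in\Hc$,
\[
\delta(z)^m|D_v^mh(z)|\lesssim|\langle h,G_{z,v}\rangle|+\delta(z)^{1/2}\,\Tc H_m(z)+\delta(z)\,\Tc|h|(z).
\]
\end{prop}

\begin{proof}
Start from $\langle h^\eps,\chi g^\eps\rangle$. Apply \eqref{Eqn::P1} $m$ times, with \eqref{Eqn::P0} in place of the first application if $\kappa=0$. Then apply \eqref{Eqn::P2} $m$ times. At each step we continue only with the first term on the right, whose coefficient is again Lipschitz. Now let $\eps\to0$. This is justified by \eqref{Eqn::Limit}: by \eqref{Eqn::k} and \eqref{Eqn::gEst}, the functions $r^lD_v^lg^\eps$ and $r^{m-1}D_v^mg^\eps$ converge boundedly. We obtain
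\begin{equation}\label{Eqn::Main}
\langle h,\chi g\rangle=\int_\Omega a\,\delta^MD_v^mh\,\overline{D_v^mg}\,dV+\sum_{j,l\le m}\int_\Omega e_{jl}\,\delta^jD_v^jh\;\overline{\delta^lD_v^lg}\,d\mu.
\end{equation}
Here the $e_{jl}$ are uniformly bounded and vanish outside $B(z,R)$, and
\[
a=\frac{\chi\,|\nabla r|^{1-\kappa}}{M!\,|b|^{2m}}\Big(\frac r\delta\Big)^M
\]
is uniformly Lipschitz on $\overline\Omega$, with $a(z)\approx1$.

Since $A\ge3$, \eqref{Eqn::gEst} and \eqref{Eqn::THj} bound the sum in \eqref{Eqn::Main} by $C\delta(z)\Tc|h|(z)$. The same bound holds for the error made by replacing $D_v^mg$ with $k_z$ in the first integral. By Corollary~\ref{Cor::Bell} it also holds for $\langle h,u\rangle$. Therefore
\[
\Big|\int_\Omega a\,\delta^M(D_v^mh)\,\overline{k_z}\,dV\Big|\lesssim|\langle h,G_{z,v}\rangle|+\delta(z)\Tc|h|(z).
\]

By Cauchy's estimates, and \eqref{Eqn::Hardy} if $\kappa=0$, we have $D_v^mh\in A^2(\delta^M)$. If $a$ is replaced by the constant $a(z)$, the integral therefore equals $a(z)\delta(z)^mD_v^mh(z)$. Since $|a(w)-a(z)|\lesssim d(z,w)^{1/2}$, the error is by \eqref{Eqn::k} at most a constant times
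\[
\int_\Omega\frac{\delta(z)^A\delta(w)^{A-1}}{d(z,w)^{2A+Q-1/2}}H_m(w)\,d\mu(w)\le\delta(z)^{1/2}\,\Tc H_m(z).\qedhere
\]
\end{proof}

\section{Estimates for the Bergman and Szeg\H o Kernels}\label{Sec::Kernel}

\begin{proof}[Proof of Theorem~\ref{Thm::Kernel}]
Fix $w\in\Omega$, and let $h=K(\cdot,w)$ and $\phi_s=\delta^sd(\cdot,w)^{-Q-s}$. All constants will be independent of $w$. We have $|\langle h,G_{z,v}\rangle|=|G_{z,v}(w)|\lesssim\phi_1(z)$. The coefficients of the homogeneous polynomial $v\mapsto D_v^mh(z)$ are controlled by its values on the cap of transversal directions. So Proposition~\ref{Prop::Pointwise} gives
\begin{equation}\label{Eqn::Hm}
H_m\lesssim\phi_1+\delta^{1/2}\,\Tc H_m+\delta\,\Tc|h|.
\end{equation}
Where $\delta>\eps_0$ this is true by Cauchy's estimates, so it holds on all of $\Omega$.

Let $\delta(z)\le\eps_0$ and let $v$ be the unit vector along $\nabla\delta(z)$. Taylor's formula at $z+Rv$ gives
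\begin{equation}\label{Eqn::Taylor}
|\nabla^jh(z)|\lesssim\int_\Omega|h|\,d\mu+\int_0^R\frac{H_m(z+tv)}{(\delta(z)+t)^{j+1}}\,dt,\qquad j=0,1.
\end{equation}
For $\delta(z)>\eps_0$ the first term alone suffices.

\smallskip\noindent\emph{Proof of \eqref{Eqn::Size}.}
By \eqref{Eqn::THj} and \eqref{Eqn::Hm}, $H_m\lesssim\phi_1+\delta^{1/4}\,\Ic|h|$. Insert this in \eqref{Eqn::Taylor} with $j=0$ and use \eqref{Eqn::Ray}. The result is $|h|\lesssim\phi_0+\Ic|h|$. Lemma~\ref{Lem::Iterate} then gives
\begin{equation}\label{Eqn::Almost}
|K(z,w)|\lesssim d(z,w)^{-Q}+L(w),\qquad\text{where }L(w):=\int_\Omega|K(\cdot,w)|\,d\mu<\infty.
\end{equation}
It remains to bound $L$. Integrate \eqref{Eqn::Almost} in $z$ over $\{\delta<\eta\}$. By \eqref{Eqn::Dyadic} the first term has bounded integral. For a small fixed $\eta$ the second can be absorbed, so
\[
L(w)\lesssim1+\sup_{\delta(z)\ge\eta}|K(z,w)|.
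\]
If $\delta(z)\ge\eta$, then $L(z)\lesssim K(z,z)^{1/2}\lesssim1$. Using \eqref{Eqn::Almost} with the variables exchanged, we get $|K(z,w)|=|K(w,z)|\lesssim1$ for such $z$. Thus $L\lesssim1$, and \eqref{Eqn::Size} follows.

\smallskip\noindent\emph{Proof of \eqref{Eqn::Grad}.}
We claim that $\Tc\phi_s\lesssim\phi_s$ for $0\le s\le1$. Write $d=d(z,w)$ and split the integral $\Tc\phi_s(z)$ in two.
\begin{itemize}
\item Where $d(x,w)\ge cd$, we have $\phi_s(x)\lesssim d(z,x)^sd^{-Q-s}$. By \eqref{Eqn::Dyadic} this part is $O(\phi_s(z))$.
\item Where $d(x,w)<cd$, we have $d(z,x)\approx d$ and $\phi_s(x)\le d(x,w)^{-Q}$. This part is $O(\delta(z)^2d^{-Q-2})$.
\end{itemize}
The claim follows. By \eqref{Eqn::Size} and Cauchy's estimates, $H_m\lesssim\phi_0$. One application of \eqref{Eqn::Hm} gives $H_m\lesssim\phi_{1/2}$, and a second gives $H_m\lesssim\phi_1$. Now \eqref{Eqn::Taylor} with $j=1$ yields
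\[
|\nabla h(z)|\lesssim1+\int_0^R\frac{dt}{(\delta(z)+t)(d+t)^{Q+1}}\lesssim d^{-Q-1}\log\frac{2d}{\delta(z)}.
\]

\smallskip\noindent\emph{Proof of \eqref{Eqn::CZ}.}
We only use $|\nabla h|\lesssim\delta^{-1/4}d(\cdot,w)^{-Q-3/4}$. Let $\tau=d(z,z')\le cd$, so $\tau$ is small. Let $v$ be as in \eqref{Eqn::Taylor}, let $X=z'-z$, and put $z_{s,t}=z+sX+tv$ for $0\le s\le1$. Then $|X|^2+|\partial\rho(z)\cdot X|\le\tau$ and $|\delta(z+sX)|\lesssim\tau$. So for $t_0=C\tau$ with $C$ large, and $t_0\le t\le R$,
\[
\delta(z_{s,t})\approx t,\qquad d(z_{s,t},w)\approx d+t,\qquad\Theta_{z_{s,t}}(X)\lesssim\tau/t.
\]
By \eqref{Eqn::Mean}, $|D_XD_vh(z_{s,t})|\lesssim\tau^{1/2}t^{-3/4}(d+t)^{-Q-3/4}$. Also $|D_Xh(z_{s,R})|\lesssim\tau^{1/2}$. Integrating in $t$ and then in $s$ gives
\[
|h(z+t_0v)-h(z'+t_0v)|\lesssim\tau^{1/2}d^{-Q-1/2}.
\]
On each of the segments $[z,z+t_0v]$ and $[z',z'+t_0v]$, the variation of $h$ is $O(\tau^{3/4}d^{-Q-3/4})$. This proves \eqref{Eqn::CZ}.
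\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor::Lp}]
Lemma~\ref{Lem::Geom}(ii) gives $\int_\Omega d(z,\cdot)^{-n-1}\delta^{-\alpha}dV\lesssim\delta(z)^{-\alpha}$ for $0<\alpha<1$. The Bergman case follows from \eqref{Eqn::Size} and Schur's test.

By \eqref{Eqn::Grad} and Hermitian symmetry, the Szeg\H o kernel extends continuously to $\overline\Omega\times\overline\Omega$ minus the boundary diagonal. Thus \eqref{Eqn::Size} and \eqref{Eqn::CZ} hold on $b\Omega$, in both variables. The projection of $f\in L^2(b\Omega)$ is the nontangential limit of $\int K(z,\xi)f(\xi)\,dS(\xi)$. It is therefore given by the same integral at almost every boundary point off the support of $f$. The projection is bounded on $L^2$, and $(b\Omega,d,dS)$ is a space of homogeneous type by Lemma~\ref{Lem::Geom}. Hence it is a Calder\'on--Zygmund operator. Such operators are of weak type $(1,1)$ and bounded on $L^p$ for $1<p<\infty$ \cite{CW}.
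\end{proof}

\section{Estimates on Transversal Discs}\label{Sec::Discs}

The first lemma bounds one component of $D_v^3F$. The second recovers the whole vector.

\begin{lem}\label{Lem::Disc}
Let $F:\Omega\to\tO$ be holomorphic, with $\tilde\delta\circ F\lesssim\delta$ and $|\nabla F|^2\lesssim\delta^{-\beta}$ for some $0\le\beta<1$. If $\delta(x)$ is small and $v$ is transversal at $x$, then
\[
|\partial\tilde\rho(F(x))\cdot D_v^3F(x)|\lesssim\delta(x)^{-1-\beta}.
\]
\end{lem}

\begin{proof}
Let $t=r_v(x)\approx\delta(x)$ and $\zeta=x-tv\in b\Omega$. For $\lambda\in\C$ put
\[
r(\lambda)=r_v(\zeta+\lambda v),\qquad f(\lambda)=F(\zeta+\lambda v),\qquad u=\tilde\rho\circ f.
\]
We work on $\omega=\{|\lambda|<R_1:r(\lambda)>0\}$, where $R_1$ is small and fixed and $t\ll R_1$. There $u$ is locally $C^{1,1}$, with $|u|\lesssim r$ and $|\Delta u|\lesssim|f'|^2\lesssim r^{-\beta}$.

Let $b_0=\partial_\lambda r(0)$ and $\ell(\lambda)=2\re(b_0\lambda)$. Then $r=\ell+O(|\lambda|^2)$ and $\ell(t)=t$. Define the approximate reflection
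\[
\lambda^*=\lambda-r(\lambda)/b_0.
\]
It fixes the curve $\{r=0\}$, and it satisfies
\[
\partial_\lambda\lambda^*=O(|\lambda|),\qquad|\lambda^*|=|\lambda|+O(|\lambda|^2),\qquad\ell(\lambda^*)=-r(\lambda)+O(|\lambda|^2).
\]
Use the second relation for $|\lambda|\ge4t$ and the third for $|\lambda|<4t$. They give $|\lambda^*-t|\gtrsim|\lambda|+t$ on $\omega$.

Let $\theta$ be a smooth radial function with compact support in the unit disc and equal to $1$ near $0$. Choose $c>0$ so that $r\approx t$ on the disc $B_t=\{|\lambda-t|\le ct\}$. Put
\[
\Gamma_1=\frac{1-\theta((\lambda-t)/ct)}{(\lambda-t)^3},\qquad\Gamma_2=\frac1{(\lambda^*-t)^3},\qquad\Gamma=\theta(\lambda/R_1)(\Gamma_1-\Gamma_2).
\]
Then $\Gamma\in C^{1,1}(\overline\omega)$, $\Gamma=0$ on $\{r=0\}$, and $|\Gamma|\lesssim(|\lambda|+t)^{-3}$. From $\partial_\lambda\Gamma_2=-3(\lambda^*-t)^{-4}\partial_\lambda\lambda^*$ we get $|\Delta\Gamma_2|\lesssim(|\lambda|+t)^{-4}$. Hence also $|\Delta\Gamma-\Delta\Gamma_1|\lesssim(|\lambda|+t)^{-4}$.

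We have $\int_\omega u\,\Delta\Gamma=\int_\omega\Gamma\,\Delta u$. To see this, replace $\Gamma$ by $(1-\theta(r/\eta))\Gamma$ and let $\eta\to0$. Both $u$ and $\Gamma$ are $O(r)$, so the extra terms stay bounded, and they are supported in a set of area $O(\eta)$. It follows that
\begin{equation}\label{Eqn::Green}
\Big|\int_\omega u\,\Delta\Gamma_1\Big|\lesssim\int_\omega\frac{r^{-\beta}}{(|\lambda|+t)^3}+\int_\omega\frac r{(|\lambda|+t)^4}\lesssim t^{-1-\beta}.
\end{equation}

The function $\Delta\Gamma_1$ is supported in $B_t$ and is $O(t^{-5})$. It is the product of $(\lambda-t)^{-3}$ and a function of $|\lambda-t|$. On $B_t$, Taylor's formula for $\tilde\rho$ gives
\[
u=u(t)+q+\bar q+O(t^{2-\beta}),\qquad q(\lambda)=\partial\tilde\rho(f(t))\cdot(f(\lambda)-f(t)).
\]
The error term contributes $O(t^{-1-\beta})$ to $\int u\,\Delta\Gamma_1$. By angular orthogonality, the only other contribution comes from the cubic Taylor term of the holomorphic function $q$. Since
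\[
\int(\lambda-t)^3\Delta\Gamma_1=-12\int(\lambda-t)^2\,\partial_{\bar\lambda}\Gamma_1=-12\pi,
\]
this contribution is $-2\pi q'''(t)=-2\pi\,\partial\tilde\rho(F(x))\cdot D_v^3F(x)$. The lemma follows from \eqref{Eqn::Green}.
\end{proof}

\begin{lem}\label{Lem::Levi}
Let $w_0\in\tO$ with $\tilde\delta(w_0)$ small. Let $Y:\widetilde E(w_0)\to\C^n$ be holomorphic, with $|\partial\tilde\rho\cdot Y|\le\eta$ on $\widetilde E(w_0)$. Then $|Y(w_0)|\lesssim\eta\,\tilde\delta(w_0)^{-1/2}$.
\end{lem}

\begin{proof}
Choose unitary coordinates in which $w_0=0$ and $\partial\tilde\rho(0)$ is a multiple of $dw_n$. The set $\widetilde E(w_0)$ contains a closed ball $B=\{w_n=0,\ |w|\le\tau\}$ with $\tau\approx\tilde\delta(w_0)^{1/2}$. Write $Y^\top=(Y_1,\dots,Y_{n-1},0)$. As $\partial\tilde\rho$ is Lipschitz,
\begin{equation}\label{Eqn::Yn}
|Y_n|\lesssim\eta+\tau|Y^\top|\qquad\text{on }B.
\end{equation}
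So it suffices to show $\tau|Y^\top(0)|\lesssim\eta$, and we may assume $Y^\top(0)\ne0$.

Let $p\in B$ maximize $(\tau-|p|)|Y^\top(p)|$. Put $s=(\tau-|p|)/2$, $y=|Y^\top(p)|$ and $X=Y^\top(p)/y$. Then $|Y^\top(p+\lambda X)|\le2y$ for $|\lambda|\le s$. Let $0<\gamma<1$. The Schwarz lemma and \eqref{Eqn::Yn} give
\[
|Y(p+\lambda X)-yX|\lesssim(\gamma+\tau)y+\eta,\qquad|\lambda|\le\gamma s.
\]
The function $\Phi(\lambda)=(\partial\tilde\rho\cdot Y)(p+\lambda X)$ is Lipschitz. Since $Y$ is holomorphic, for almost every $|\lambda|\le\gamma s$ we have
\[
\partial_{\bar\lambda}\Phi=y\,\partial_{\bar\lambda}\partial_\lambda\big[\tilde\rho(p+\lambda X)\big]+O\big((\gamma+\tau)y+\eta\big).
\]
The first term on the right is at least $\tilde c_0y$. By Stokes' theorem, the mean of $\partial_{\bar\lambda}\Phi$ over the disc has modulus at most $\eta/(\gamma s)$. For a small fixed $\gamma$ and small $\tau$ we conclude that $sy\lesssim\eta$. Finally $\tau|Y^\top(0)|\le2sy$ by the choice of $p$.
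\end{proof}

\section{Proof of the Mapping Theorem}\label{Sec::Proof}

\begin{proof}[Proof of Theorem~\ref{Thm::Map}]
The map $F$ is a finite branched covering. The functions $\tilde\rho\circ F$ and $w\mapsto\max\{\rho(z):F(z)=w\}$ are negative and plurisubharmonic. As in \cite{Pin74}, the Hopf lemma gives
\begin{equation}\label{Eqn::Hopf}
c_1\delta\le\tilde\delta\circ F\le C_1\delta.
\end{equation}
Let $J=\det F'$. By change of variables, $J\in L^2(\Omega)$. In this proof $\kappa=1$.

\smallskip\noindent\emph{Step 1: estimates for $J$ and $JF$.}
For $h\in\Hc$ put $\tilde h(w)=\sum_{F(z)=w}h(z)/J(z)$. This function is holomorphic off the critical values and square integrable, so it extends to an element of the Bergman space of $\tO$. Let $\ell$ be one of $1,w_1,\dots,w_n$. By change of variables, Corollary~\ref{Cor::Bell} on $\tO$, and \eqref{Eqn::Hopf},
\begin{equation}\label{Eqn::Transform}
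\Big|\int_\Omega h\,\overline{J\cdot(\ell\circ F)}\Big|=\Big|\int_{\tO}\tilde h\,\bar\ell\Big|\lesssim\int_{\tO}|\tilde h|\,\tilde\delta\lesssim\int_\Omega|h||J|\,d\mu.
\end{equation}
Take $h=K(\cdot,z)$ and $\ell=1$. By \eqref{Eqn::Size} we get $|J|\lesssim\Ic|J|$, so $J$ is bounded by Lemma~\ref{Lem::Iterate}. Next take $h=\partial_{\bar z_j}K(\cdot,z)$. By \eqref{Eqn::Grad} and \eqref{Eqn::Dyadic},
\begin{equation}\label{Eqn::JF}
|\nabla J|+|\nabla(JF)|\lesssim\delta^{-\eps}\qquad\text{for every }\eps>0.
\end{equation}
In particular $J$ is continuous on $\overline\Omega$.

\smallskip\noindent\emph{Step 2: $J$ has no zero.}
Fix $\zeta\in b\Omega$. Let $u=\tilde\rho\circ F$, extended by $0$ to $b\Omega$, and let
\[
\Psi=\tfrac{c_1}2\rho-\Lambda\rho^2-\gamma|\cdot-\zeta|^2.
\]
Here $\gamma>0$ is small and fixed, and $\Lambda$ is large. The constants below do not depend on $\Lambda$.

The function $u-\Psi$ is nonnegative on $b\Omega$. By \eqref{Eqn::Hopf} it is negative on the inner normal near $\zeta$. So it has a negative minimum at some $z\in\Omega$. At this point $\Lambda\delta^2+\gamma|z-\zeta|^2\le C_1\delta$, and hence
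\begin{equation}\label{Eqn::Min}
\Lambda\delta(z)\le C_1,\qquad\gamma|z-\zeta|^2\le C_1\delta(z).
\end{equation}
Thus $z\to\zeta$ as $\Lambda\to\infty$. With $\sigma=\frac{c_1}2+2\Lambda\delta(z)$ we have
\[
\partial u(z)=\partial\Psi(z)=\sigma\,\partial\rho(z)-\gamma\,\overline{(z-\zeta)}.
\]
So $|\partial u(z)|\gtrsim1$ for large $\Lambda$.

Let $X$ be a unit vector with $\partial u(z)\cdot X=0$. The last formula and \eqref{Eqn::Min} give $\Lambda|\partial\rho(z)\cdot X|^2\le4c_1^{-2}C_1^2\gamma$. We compare means over the circle $\{z+\lambda X:|\lambda|=s\}$ as $s\to0$. The mean of $\Psi-\Psi(z)$ is at least
\[
s^2\big(\sigma c_0-2\Lambda|\partial\rho(z)\cdot X|^2-\gamma+o(1)\big)\ge s^2\big(\tfrac14c_0c_1+o(1)\big),
\]
if $\gamma$ is small enough. By Taylor's formula for $\tilde\rho$, the mean of $u-u(z)$ is at most $Cs^2(|F'(z)X|^2+o(1))$. Since $z$ minimizes $u-\Psi$, we get $|F'(z)X|\gtrsim1$.

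So $F'(z)$ maps $\ker\partial u(z)$ into $\ker\partial\tilde\rho(F(z))$ with a uniform lower bound. On the one-dimensional quotients it acts by a factor of modulus $|\partial u(z)|/|\partial\tilde\rho(F(z))|\gtrsim1$. Hence $|J(z)|\gtrsim1$, and letting $\Lambda\to\infty$ gives $J(\zeta)\ne0$. The zero set of $J$ is therefore compact in $\Omega$. As $n\ge2$, it is empty. This proves (ii), and \eqref{Eqn::JF} becomes
\begin{equation}\label{Eqn::AlmostLip}
|\nabla F|\lesssim\delta^{-\eps}\qquad\text{for every }\eps>0.
\end{equation}

\smallskip\noindent\emph{Step 3: the exponent $\frac32$.}
Suppose that $|\nabla F|^2\lesssim\delta^{-\beta}$ with $0\le\beta<1$. We claim that
\begin{equation}\label{Eqn::Boot}
|\nabla^2F|\lesssim\delta^{-\frac12-\beta}.
\end{equation}
Let $\delta(z)$ be small. By Step 2, $F$ is an unbranched covering. So on the convex set $\widetilde E(F(z))$ there is a branch $\Phi$ of $F^{-1}$ with $\Phi(F(z))=z$. By \eqref{Eqn::Hopf}, $\delta\circ\Phi\approx\delta(z)$ there. Cramer's rule and \eqref{Eqn::AlmostLip} give $|\nabla\Phi|\lesssim\delta(z)^{-1/4}$, so $|\Phi-z|\lesssim\delta(z)^{1/4}$.

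Let $v$ be a unit vector whose angle with $\nabla\delta(z)$ is at most $\pi/6$. Then $v$ is transversal at every point of the image of $\Phi$. By Lemma~\ref{Lem::Disc}, the map $Y=(D_v^3F)\circ\Phi$ satisfies $|\partial\tilde\rho\cdot Y|\lesssim\delta(z)^{-1-\beta}$. Lemma~\ref{Lem::Levi} gives $|D_v^3F(z)|\lesssim\delta(z)^{-3/2-\beta}$. Polarizing in $v$, we get $|\nabla^3F|\lesssim\delta^{-3/2-\beta}$. Integration along the normal proves \eqref{Eqn::Boot}.

By \eqref{Eqn::AlmostLip} we may take $\beta=\frac14$. Then $|\nabla^2F|\lesssim\delta^{-3/4}$, so $\nabla F$ is bounded. We may now take $\beta=0$, and we obtain $|\nabla^2F|\lesssim\delta^{-1/2}$. The Hardy--Littlewood lemma gives (i). For a biholomorphism, apply the result also to $F^{-1}$.
\end{proof}

\appendix
\section{Review of the Geometry and of Quoted Results}\label{Sec::Review}

Sections~\ref{Sec::Weighted}--\ref{Sec::Proof} use the following known results.

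\smallskip\noindent\emph{H\"ormander's estimate} \cite{Hor}, in the form for nonsmooth weights given in \cite[Appendix]{Blo}. Let $U$ be pseudoconvex, let $\varphi$ be plurisubharmonic on $U$, and let $\alpha$ be a $\dbar$-closed $(0,1)$-form with $L^2_{\rm loc}$ coefficients. Suppose that $i\bar\alpha\wedge\alpha\le H\,i\partial\dbar\varphi$ with $0\le H\in L^\infty_{\rm loc}$. Then $\dbar u=\alpha$ has a solution with
\begin{equation}\label{Eqn::Hormander}
\int_U|u|^2e^{-\varphi}\le\int_UHe^{-\varphi}.
\end{equation}

\smallskip\noindent\emph{The Hardy space} consists of the holomorphic $h$ whose nontangential maximal function $h^*$ is in $L^2(b\Omega)$. On every bounded Lipschitz domain such $h$ have nontangential limits almost everywhere, and by \cite{Dah79,Dah80},
\begin{equation}\label{Eqn::Hardy}
\|h^*\|_{L^2(b\Omega)}^2+\int_\Omega\big(|h|^2+\operatorname{dist}(\cdot,b\Omega)|\nabla h|^2\big)\,dV\lesssim\|h\|_{L^2(b\Omega)}^2.
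\end{equation}

\smallskip\noindent\emph{The Hopf and Hardy--Littlewood lemmas.} On a bounded $C^{1,1}$ domain we have $\delta\approx\operatorname{dist}(\cdot,b\Omega)$. A negative subharmonic function is at most $-c\delta$. A function with $|\nabla f|\lesssim\delta^{s-1}$, where $0<s<1$, belongs to $C^s(\overline\Omega)$.

\begin{lem}\label{Lem::Geom}
\begin{enumerate}[(i)]
\item $d(z,w)\approx d(w,z)$ and $d(z,w)\lesssim d(z,x)+d(x,w)$.
\item For $\alpha>-1$ we have $\int_{\{w\in\Omega:\,d(z,w)<\tau\}}\delta^\alpha dV\lesssim\tau^{n+1+\alpha}$. For $z\in b\Omega$ and $\tau\le1$, the set $\{w\in b\Omega:d(z,w)<\tau\}$ has area comparable to $\tau^n$.
\item For a small fixed $\eps_1>0$ and all $z\in\Omega$, the convex set
\[
E(z)=\{x:|x-z|^2+|\partial\rho(z)\cdot(x-z)|<\eps_1\delta(z)\}
\]
lies in $\Omega$. On it $\delta\approx\delta(z)$ and $d(\cdot,w)\approx d(z,w)$. For holomorphic $f$,
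\begin{equation}\label{Eqn::Mean}
|f(z)|^2\lesssim\delta(z)^{-n-1}\int_{E(z)}|f|^2,\qquad|D_Xf(z)|\lesssim\Theta_z(X)^{1/2}\sup_{E(z)}|f|.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) holds because $\partial\rho$ is Lipschitz. In (ii) we may assume that $\tau$, and hence $\delta(z)$, is small. Take unitary coordinates $(w',w_n)$ centered at $z$ in which $\partial\rho(z)$ is a positive multiple of $dw_n$. Then $(w',\im w_n,\delta)$ are bi-Lipschitz coordinates near $z$, and
\[
d(z,w)\approx\delta(z)+\delta(w)+|\im w_n|+|w'|^2.
\]
This gives (ii). For (iii), Taylor's formula gives $|\delta-\delta(z)|\le\delta(z)/2$ on $E(z)$, and the statement on $d$ follows from (i). The set $E(z)$ is circled about $z$ and has volume at least $c\delta(z)^{n+1}$. So \eqref{Eqn::Mean} follows from the mean value property and Cauchy's estimate.
\end{proof}

By (ii), $\mu\{d(z,\cdot)<\tau\}\lesssim\tau^{Q+1}$. Summing over dyadic shells gives, for $\alpha>0$,
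\begin{equation}\label{Eqn::Dyadic}
\int_{d(z,\cdot)<\tau}d(z,\cdot)^{\alpha-Q-1}d\mu\lesssim\tau^\alpha,\qquad\int_{d(z,\cdot)\ge\tau}d(z,\cdot)^{-\alpha-Q-1}d\mu\lesssim\tau^{-\alpha}.
\end{equation}
For $\tau=\delta(z)$ the second integral is over all of $\Omega$.

\begin{lem}\label{Lem::Iterate}
Let $0\le\phi\in L^1(\mu)$, $w\in\Omega$ and $\lambda\ge0$. If $\phi\le C(\lambda\,d(\cdot,w)^{-Q}+\Ic\phi)$, then $\phi\le C'(\lambda\,d(\cdot,w)^{-Q}+\int\phi\,d\mu)$, where $C'$ depends only on $C$ and $\rho$.
\end{lem}

\begin{proof}
Let $q=Q+1$ and $0<\alpha,\alpha'\le q$. Consider
\[
\int d(z,x)^{\alpha-q}d(x,w)^{\alpha'-q}d\mu(x).
\]
Split it into the regions $d(z,x)<c\,d(z,w)$ and $d(x,w)<c\,d(z,w)$, and the rest, where $d(z,x)\approx d(x,w)$. By \eqref{Eqn::Dyadic} the integral is $O(d(z,w)^{\alpha+\alpha'-q})$ if $\alpha+\alpha'<q$, and it is bounded if $\alpha+\alpha'>q$. If $\alpha+\alpha'=q$, decreasing $\alpha'$ slightly shows that it is $O(d(z,w)^{-1/8})$.

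The kernel of $\Ic$ corresponds to $\alpha=\frac14$. Hence $\Ic[d(\cdot,w)^{-Q}]\lesssim d(\cdot,w)^{-Q}$, and $\Ic^{4q+1}$ has a bounded kernel. Iterate the hypothesis $4q+1$ times.
\end{proof}

A bounded domain with $C^{1,1}$ defining function $\varrho$ is \emph{strongly $\C$-linearly convex} if $|\partial\varrho(\zeta)\cdot(\zeta-z)|\ge c|\zeta-z|^2$ for all $\zeta\in b\Omega$ and $z\in\Omega$. The next lemma serves only to compare our hypothesis with that of \cite{LS14}.

\begin{lem}\label{Lem::CConvex}
A bounded $C^{1,1}$ strongly $\C$-linearly convex domain is $C^{1,1}$ strongly pseudoconvex.
\end{lem}

\begin{proof}
Use a local defining function $\varrho=-r_v$. For $\zeta\in b\Omega$ and a complex tangent unit vector $X$, the hypothesis gives $\operatorname{dist}(\zeta+\lambda X,\Omega)\gtrsim|\lambda|^2$. Averaging over $\arg\lambda$, we get $\Lc\varrho(X)\gtrsim1$ if $\nabla\varrho$ is differentiable at $\zeta$. As $\nabla\varrho$ is Lipschitz and constant along $v$, it follows that
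\[
\Lc\varrho(X)\ge c|X|^2-C|\partial\varrho\cdot X|^2\qquad\text{for all }X\in\C^n,
\]
almost everywhere near $\zeta$. The gradients of the local defining functions are positive multiples of one another on $b\Omega$. So the inequality persists near $b\Omega$ after patching them with a partition of unity. Then $e^{\Lambda\varrho}-1$ is uniformly strictly plurisubharmonic near $b\Omega$ for large $\Lambda$. To extend it inside, compose with a convex nondecreasing function that is constant below a small negative level and is the identity near $0$. Then add a small multiple of $\chi|z|^2$, where $\chi\in C_c^\infty(\Omega)$ equals $1$ on a large compact set.
\end{proof}

\section{The Counterexample for Exponents above $\frac32$}\label{Sec::Example}

The example is a shear of the ball, the usual way to exhibit the loss of half a derivative; compare \cite{PK,Khu}.

\begin{prop}
Let $n\ge2$ and $s>\frac32$. There is a biholomorphism $F$ from the unit ball $\mathbb B\subset\C^n$ onto a bounded $C^2$ strongly pseudoconvex domain such that $F\notin C^s(\overline{\mathbb B})$.
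\end{prop}

\begin{proof}
Choose $\frac32<a<\min(s,2)$ and put $F(z)=(z_1+(1-z_n)^a,z_2,\dots,z_n)$. Then $F\notin C^s(\overline{\mathbb B})$. Extend $(1-z_n)^a$ from the closed unit disc to a $C^1$ function on $\C$. This makes $F$ a $C^1$ diffeomorphism of $\C^n$, so $\tO=F(\mathbb B)$ is a $C^1$ domain.

Let $\tilde\rho=|F^{-1}|^2-1$ on the closure of $\tO$. In the coordinates $z=F^{-1}(w)$, the only terms of $\nabla^2\tilde\rho$ that are not obviously continuous are multiples of $\bar z_1(1-z_n)^{a-2}$ and its conjugate. On $\mathbb B$ we have $|z_1|^2\le2|1-z_n|$. So these terms are $O(|1-z_n|^{a-3/2})$, and they are continuous too. By Whitney's theorem $\tilde\rho$ has a $C^2$ extension. Its gradient does not vanish on $b\tO$, and $\Lc\tilde\rho(X)=|(F^{-1})'X|^2\gtrsim|X|^2$ on $\tO$. Hence $\tO$ is $C^2$ strongly pseudoconvex.
\end{proof}

\end{document}
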